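\documentclass[12pt, letterpaper]{amsart}

\title{The P-Ideal Dichotomy and the Size of the Continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\QQQ}{\mathbb{Q}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\HHH}{\mathbb{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PID}{\mathrm{PID}}
\newcommand{\PFA}{\mathrm{PFA}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\sk}{sk}
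\DeclareMathOperator{\ran}{ran}

\begin{document}

\begin{abstract}
We show, relative to a supercompact cardinal, that the P-ideal dichotomy
puts no upper bound on the continuum, even when it is combined with
$\pp>\aleph_1$. This answers a question of Todorcevic.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

An \emph{ideal on} a set $X$ will always consist of countable subsets of
$X$ and contain all the finite ones.

\begin{Def}
An ideal $\I$ on $X$ is a \emph{P-ideal} iff for all $I_n\in\I$
($n<\omega$) there is an $I\in\I$ with $I_n\subseteq^* I$ for every $n$.
A set $Y\subseteq X$ is \emph{orthogonal} to $\I$ iff $Y\cap I$ is finite
for all $I\in\I$, and $\I$ is \emph{trivial} iff $X$ is a countable union
of orthogonal sets. The \emph{P-ideal dichotomy} ($\PID$) says that for
every non-trivial P-ideal $\I$, on any set $X$, there is an uncountable
$H\subseteq X$ with $[H]^{\le\omega}\subseteq\I$.
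\end{Def}

The dichotomy comes from Abraham and Todorcevic \cite{AT} for
$X=\omega_1$, and from Todorcevic \cite{To00} in general. It follows from
$\PFA$ and is consistent with $\CH$. It implies Suslin's Hypothesis
\cite{AT}, the failure of $\square(\theta)$ for all regular
$\theta>\omega_1$ \cite{To00}, and the Singular Cardinals Hypothesis
\cite{Vi}. It also has an effect on the reals:

\begin{Theorem}[Todorcevic; see {\cite[Corollary 21.8]{To11}}]
\label{thm:b}
$\PID$ implies $\bb\le\aleph_2$.
\end{Theorem}

Todorcevic asked whether $\PID$ implies $\cc\le\aleph_2$; see
\cite{To11,GT} for background on the dichotomy.

Several consequences of $\PFA$ are known to be compatible with a large
continuum. Kunen and Raghavan \cite{KR} proved this for the non-existence
of Gregory trees. Such a tree, like the usual poset for a P-ideal, is
proper and adds no reals, and they replace it by a Suslin subtree in the
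course of a c.c.c.\@ iteration for $\MA$. Asper\'o and Mota \cite{AM}
developed iterations with side conditions for problems of this kind. Dow
and Shelah \cite{DS} obtained a large continuum with no S-spaces. The
closest result to ours is due to Asper\'o and Golshani \cite{AG}, whose
models with $\cc>\aleph_2$ satisfy the dichotomy for $\aleph_1$--generated
P-ideals on $\omega_1$. The full dichotomy is a different matter. It is
also a reflection principle for ideals on arbitrarily large sets, and by
Theorem \ref{thm:b} it fails in every model of $\MA+\cc>\aleph_2$.

We answer Todorcevic's question in the negative. Here $\mathcal M$ is the
ideal of meager sets of reals.

\begin{Theorem}\label{thm:main}
Let $\kappa$ be supercompact, and let $\lambda>\kappa$ satisfy
$\lambda^{<\lambda}=\lambda$. Then some $\kappa$--c.c.\@ poset forces
$\PID$ together with
\[
\pp=\mathrm{non}(\mathcal M)=\kappa=\aleph_2
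\quad\text{and}\quad
\mathrm{cov}(\mathcal M)=\cc=\lambda .
\]
\end{Theorem}

If GCH holds in the ground model, then $\lambda$ may be any regular
cardinal above $\kappa$; so $\cc$ can be $\aleph_3$ or
$\aleph_{\omega+1}$, for example. All the consequences of
$\PID+\pp>\aleph_1$ hold in these models. Among them are
$\omega_1\to(\omega_1,\alpha)^2$ for all $\alpha<\omega_1$, and the
statement that there are only five cofinal types of directed sets of size
at most $\aleph_1$ (Todorcevic; see \cite{RT}).

Our poset has finite conditions. It has one coordinate for each name for a
non-trivial P-ideal over each suitable complete suborder of size less than
$\kappa$; that suborder is all that the coordinate remembers. The
coordinates cannot act independently. For instance, if two ideals on one
set have no infinite member in common, then the sets $H$ added for them
must have finite intersection. So the side conditions form a timetable.
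Each point of $H$ is added during an interval of countable ordinals. Once
two coordinates have been linked by a side condition, each must be idle
while the other is adding a point, unless it lies in the memory of the
other.

Some ingredients are borrowed. Models as side conditions, and the poset
with finite conditions for a single P-ideal, are due to Todorcevic
\cite{To84,To14}. Iterations with restricted memory are due to Shelah (see
\cite{Sh}), and they are combined with side conditions in \cite{AG}. Our
coherence requirement is modeled on Krueger's adequate sets \cite{Kr} and
Neeman's decorations \cite{Ne}, and our stations play the role of the
markers of \cite{AM}. Step 2 in the proof of Lemma \ref{lem:key} is a form
of the density argument of \cite{AT,To00}. The new ingredients are the
timetable and the preservation theorem that it yields.

Sections \ref{sec:conv} and \ref{sec:side} develop the side conditions,
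and Section \ref{sec:poset} defines the poset. Section \ref{sec:pres}
contains the preservation theorem, and Theorem \ref{thm:main} is deduced in
Section \ref{sec:final}. Our argument does not settle the following:

\begin{Question}
Is $\PID+\cc>\aleph_2$ consistent with $\MA(\aleph_1)$? With the
non-existence of Gregory trees? With $\mathfrak d\le\aleph_2$?
\end{Question}

\section{Notational Conventions for Elementary Submodels}\label{sec:conv}

Fix $\kappa$ and $\lambda$ as in Theorem \ref{thm:main}, and fix an
inaccessible $\rho<\kappa$; it will become $\omega_1$. Call a set
\emph{tiny} iff it has size less than $\rho$, and \emph{small} iff it has
size less than $\kappa$. These words always refer to the ground model $\V$.
Let $\HHH=(H(\lambda),\in,<^*,\rho,\kappa)$, where $<^*$ is a well-order.
Then $|\HHH|=\lambda$, and intersections of elementary submodels of $\HHH$
are elementary.

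\begin{Def}
A \emph{model} is a tiny $M\prec\HHH$ such that $\delta_M:=M\cap\rho$ is an
ordinal. A \emph{memory} is a small $W\prec\HHH$ such that $W\cap\kappa$ is
an ordinal and $[W]^{<\rho}\subseteq W$.
\end{Def}

Every tiny subset of $\HHH$ is an element of a model, and every small
subset is an element of a memory. The inaccessibility of $\rho$ and
$\kappa$ has two consequences which we use constantly. If $M$ is a model
and $a\in M$ is tiny, then $a\cup\Pow(a)\subseteq M$. If $W$ is a memory
and $a\in W$ is small, then $a\cup\Pow(a)\subseteq W$.

Let $a\subseteq\HHH$ be tiny and let $X$ be a model or a memory. Write
$a\lhd X$ iff $a\cap X\in X$, and $a\cap Z\subseteq X$ for every small
$Z\in a\cap X$. This relation passes to subsets of $a$, and it always holds
when $X$ is a memory.

\begin{Def}
A \emph{node} is a pair $(M,M^+)$ of models with $M\in M^+$. We usually
just call it $M$. Its \emph{time} is $\delta_M$. Nodes $L,M$ with
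$\delta_L<\delta_M$ \emph{cohere} iff $L^+\lhd M$. Nodes $L,M$ of the same
time \emph{cohere} iff $a\lhd M$ for all tiny $a\in L$ and $a\lhd L$ for
all tiny $a\in M$.
\end{Def}

If $L$ and $M$ cohere and $\delta_L\le\delta_M$, then
\begin{equation}\label{eq:chain}
L\cap Z\subseteq M\quad\text{for every small }Z\in L\cap M .
\end{equation}
(For equal times, use $a=\{Z,y\}$ with $y\in L\cap Z$.)
If $L$ is a node and $L^+\lhd X$, then $L\res X:=(L\cap X,L^+\cap X)$ is a
node. It has the same time as $L$, since $L^+\cap\rho\subseteq X$.

\begin{Lemma}\label{lem:nodes}
Let $L,M$ be nodes, with $L^+\lhd X$. If $L$ coheres with $M$, then so does
$L\res X$. The converse holds provided that $L^+\cap M^+\subseteq X$.
\end{Lemma}
\begin{proof}
For the first statement, it is enough to see that $a\lhd L$ implies
$a\lhd L\cap X$. The set $a\cap L\cap X$ is a subset of $a\cap L\in L$ and
of $L^+\cap X\in X$, so it belongs to $L\cap X$. If $Z\in a\cap L\cap X$ is
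small, then $a\cap Z\subseteq L\cap Z\subseteq X$.

Now assume $L^+\cap M^+\subseteq X$. If $a\subseteq M^+$ and
$a\lhd L\cap X$, then $a\lhd L$, because $a\cap L=a\cap L\cap X$. If
$a\subseteq L^+$ and $a\cap X\lhd M$, then $a\lhd M$, because
$a\cap M\subseteq X$ and $a\lhd X$. Finally, $a\cap X\in L\cap X$ for every
tiny $a\in L$. These three remarks give the converse in all cases.
\end{proof}

\begin{Lemma}\label{lem:hull}
Let $S,L$ be models and $\xi\in S$, where $\rho\le\xi<\kappa$ and
$S\cap V_{\xi+\omega}\subseteq L$. Put
\[
S[L,\xi]=\{f(y): f\in S\text{ is a function on }V_{\xi+1},\
y\in L\cap V_{\xi+1}\}.
\]
Then $S[L,\xi]$ is the least model including $S\cup(L\cap V_{\xi+1})$. If
$\xi\le\mu\in S\cap\kappa$, and a model $N$ includes $S\cap V_{\mu+\omega}$
and $L\cap V_{\xi+1}$, then $S[L,\xi]\cap V_{\mu+\omega}\subseteq N$. In
particular, $S[L,\xi]\cap V_{\xi+\omega}\subseteq L$.
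\end{Lemma}
\begin{proof}
The $<^*$--least bijection from $(V_{\xi+1})^{<\omega}$ onto $V_{\xi+1}$
lies in $S\cap L$, so $S[L,\xi]$ is closed under the Skolem functions. If
$f(y)\in V_{\mu+n}$, then $f\cap(V_{\xi+1}\times V_{\mu+n})$ belongs to
$S\cap V_{\mu+\omega}\subseteq N$, so $f(y)\in N$. Taking $N=L$ and
$\mu=\xi$ shows that $S[L,\xi]\cap\rho=\delta_L$. The rest is clear.
\end{proof}

As in \cite{KR}, $\QQQ\subseteq_c\PPP$ means that $\QQQ$ is a complete
suborder of $\PPP$. A \emph{reduction} of $p\in\PPP$ is an $r\in\QQQ$ all
of whose extensions in $\QQQ$ are compatible with $p$. If $G$ is
$\QQQ$--generic, then $\PPP/G$ is the set of $p\in\PPP$ compatible with all
members of $G$. Each such $p$ lies in a $\PPP$--generic filter extending
$G$, in a further forcing extension.

\section{The Side Conditions}\label{sec:side}

The side conditions are defined without reference to any forcing relation.
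The coordinates of the forcing will be among the following objects.

\begin{Def}
A \emph{site} is a triple $\zeta=(W_\zeta,\xi_\zeta,\J_\zeta)$, where
$W_\zeta$ is a memory, $\xi_\zeta$ is a cardinal with
$|W_\zeta|\le\xi_\zeta<\kappa$, and
$\J_\zeta\subseteq\Pow(\xi_\zeta\times W_\zeta)$. Its \emph{rank} is
$\xi_\zeta$. Let $\Sigma$ be the set of sites.
\end{Def}

If a site $\eta$ belongs to a memory $W$, then $W_\eta\subseteq W$ and
$\xi_\eta<|W|$. So the sites in $W_\zeta$ have smaller rank than $\zeta$.
Note that $\Sigma\cap W$ is definable in $\HHH$ from $W$, since a subset of
$W$ is elementary in $\HHH$ iff it is elementary in $W$.

A \emph{station} is a pair $(\delta,c)$, where $\delta<\rho$ is its time
and $c$ is a tiny set of sites. A \emph{block at} a site $\zeta$ is a tuple
$(\zeta,\sigma,\tau,c)$, where $\sigma<\tau<\rho$ and
$c\subseteq W_\zeta\cap\Sigma$ is tiny; it \emph{starts} at $\sigma$ and
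\emph{ends} at $\tau$. Stations and blocks give rise to \emph{facts} of
three kinds:
\begin{itemize}
\item
The station $(\delta,c)$ \emph{marks} each $\eta\in c$ at time $\delta$.
It has an \emph{arrow} $\zeta\to\eta$ at time $\delta$ whenever
$\zeta\in c$ and $\eta\in c\cap W_\zeta$.
\item
The block $(\zeta,\sigma,\tau,c)$ marks $\zeta$ at times $\sigma$ and
$\tau$, and makes $\zeta$ \emph{busy} at each time in $[\sigma,\tau]$. It
has an arrow $\zeta\to\eta$ at time $\tau$ for each $\eta\in c$.
\end{itemize}
A fact records only its kind, its time, and its one or two sites. It is
\emph{located} at the site which is marked, is busy, or is the source of
the arrow. Every memory is closed under all arrows.

\begin{Def}
Let $p$ be a set of stations and blocks (and possibly other objects), and
let $v$ be a set of facts. A \emph{violation} in $p+v$ of \emph{date}
$\gamma$ consists of a station $(\delta,c)\in p$ with $\delta\le\gamma$,
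and two paths of arrows of time $\le\gamma$, leading from members of $c$ to
sites $\zeta$ and $\eta$, such that
\[
\zeta\text{ is busy at }\gamma,\qquad \eta\text{ is marked at }\gamma,
\qquad \eta\notin W_\zeta\cup\{\zeta\}.
\]
The paths may have length $0$, and each fact used must be a fact of $p$ or
a member of $v$. If $v=\emptyset$ we speak of a violation in $p$.
\end{Def}

\begin{Def}
A \emph{skeleton} is a finite set $p$ of nodes, stations and blocks such
that:
\begin{itemize}
\item[(S1)]
Any two nodes cohere.
\item[(S2)]
For each station $(\delta,c)$ there is a node $M$ of time $\delta$ such
that $c\subseteq M$, and $M\cap W_\zeta\cap\Sigma\subseteq c$ for all
$\zeta\in c$.
\item[(S3)]
For each block $(\zeta,\sigma,\tau,c)$ there are nodes $N,N'$ of times
$\sigma,\tau$, both containing $\zeta$, such that
$c=N'\cap W_\zeta\cap\Sigma$, and $p$ contains the stations
$(\sigma,N\cap W_\zeta\cap\Sigma)$ and $(\tau,c)$.
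\item[(S4)]
For each block $(\zeta,\sigma,\tau,c)$, no station and no other block marks
$\zeta$ at a time in $[\sigma,\tau]$.
\item[(S5)]
There is no violation in $p$.
\end{itemize}
$\SSS$ is the set of skeletons, ordered by $\supseteq$.
\end{Def}

Clauses (S1), (S4), (S5) pass to subsets, and (S2), (S3) pass to unions. So
two skeletons are compatible iff their union is a skeleton. Distinct blocks
at one site occupy disjoint intervals. Marks and arrows occur only at times
of nodes. Both ends of an arrow lie in a node of its time, so
\eqref{eq:chain} gives, for each node $M$ of a skeleton $p$:
\begin{equation}\label{eq:closed}
M\text{ is closed under the arrows of $p$ of time }\le\delta_M .
\end{equation}

A node $K$ is \emph{active} in $p$ iff it belongs to $p$ and
$(\delta_K,K\cap\Sigma)\in p$. We define two kinds of restriction.
\begin{itemize}
\item
If $W$ is a memory, $p\res W$ consists of $L\res W$ for each node $L\in p$,
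of $(\delta,c\cap W)$ for each station $(\delta,c)\in p$, and of the blocks
of $p$ at sites in $W$.
\item
If $K$ is active in $p$, then $p\res K$ is defined in the same way, using
only the nodes and stations of time less than $\delta_K$ and the blocks
which start before $\delta_K$.
\end{itemize}
By (S4), the blocks in $p\res K$ also end before $\delta_K$. In both cases
$p\res X\in X$. The facts of $p\res W$ are the facts of $p$ located in $W$.
The facts of $p\res K$ are the facts of $p$ which are located in $K$ and
have time less than $\delta_K$.

\begin{Lemma}\label{lem:restrict}
Let $p\in\SSS$, and let $X$ be a memory or be active in $p$. Then $p\res X$
and $p\cup p\res X$ are skeletons.
\end{Lemma}
\begin{proof}
Lemma \ref{lem:nodes} gives (S1). Witnesses for (S2) and (S3) restrict to
witnesses. There are no new blocks or facts, and each new station is
included in an old one of the same time, so (S4) and (S5) persist.
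\end{proof}

\begin{Lemma}\label{lem:cc}
$\SSS$ has the $\kappa$--c.c.
\end{Lemma}
\begin{proof}
For $p\in\SSS$, let $a_p$ be the union of the $L^+$, for $L$ a node of $p$.
This set is tiny. Among any $\kappa$ skeletons there are $\kappa$ for which
the $a_p$ form a $\Delta$--system. Let $W$ be a memory including the root,
and choose two of these, $p$ and $p'$, with $p\res W=p'\res W$.

If $L\in p$ and $M\in p'$ are nodes, then $L\res W\in p'\res W$ coheres
with $M$, so $L$ does too, by Lemma \ref{lem:nodes}. A site occurring in
both $p$ and $p'$ lies in $W$, so $p$ and $p'$ have the same blocks and
facts there. This gives (S4) for $p\cup p'$. It also shows, by following
the paths, that a violation in $p\cup p'$ whose station is in $p$ is a
violation in $p$, and likewise for $p'$. So $p\cup p'$ is a skeleton.
\end{proof}

Call a memory $W$ \emph{regular} iff $\SSS\cap W\subseteq_c\SSS$. We use
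supercompactness through a theorem of Magidor \cite{Ma}: for every large
enough regular $\chi$ and every $z\in H(\chi)$, there are a regular
$\bar\chi<\kappa$ and an elementary $j:H(\bar\chi)\to H(\chi)$ which sends
its critical point to $\kappa$ and has $z$ in its range. Call such a $j$ a
\emph{Magidor embedding} if also $\HHH,\SSS\in\ran(j)$.

\begin{Lemma}\label{lem:magidor}
If $j$ is a Magidor embedding, then $W=\ran(j)\cap\HHH$ is a regular
memory. Hence every small subset of $\HHH$ is included in a regular memory.
\end{Lemma}
\begin{proof}
Clearly $W\prec\HHH$, and $W\cap\kappa$ is the critical point, which is
above $\rho$. As $j(a)=j''a$ for tiny $a$, $W$ is a memory. Let $A$ be a
maximal antichain of $\SSS\cap W$. Its preimage $\bar A$ belongs to
$H(\bar\chi)$, and $j(\bar A)$ is a maximal antichain of $\SSS$. This
antichain is small, so it is included in $\ran(j)$, and so it equals $A$.
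\end{proof}

Let $s=(\delta,c)$ be a station of a skeleton $p$, and let $\tau\ge\delta$.
The \emph{reach} $R^p_\tau(s)$ is the closure of $c$ under the arrows of
$p$ of time $\le\tau$. The \emph{window} $v^p_\tau(s)$ is the set of facts
of $p$ which have time $\le\tau$ and are located in $R^p_\tau(s)$. By (S2)
and \eqref{eq:closed}, $R^p_\delta(s)=c$.

A later node need not contain the reach. We show next that it does contain
everything that the reach has to say about any one of their common sites.
For a tiny set $A$ of sites, put
$\xi_A=\sup(\{\rho\}\cup\{\xi_\zeta:\zeta\in A\})$. For a site $\zeta$, put
\[
Z_\zeta=W_\zeta\cup\Pow(W_\zeta)\cup\Pow(\xi_\zeta\times W_\zeta).
\]

\begin{Def}
With $p$ and $s$ as above, let $\tau\ge\delta$ be the time of a node of
$p$. A \emph{cover for $p,s$ at $\tau$} is a model $S$ containing $\tau$
and $R^p_\tau(s)$, such that $S\cap V_{\xi_A+\omega}\subseteq N$ whenever
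$A\subseteq R^p_\tau(s)$, $N$ is a model, $\xi_A\in N$, and $L^+\lhd N$ for
all nodes $L\in p$ of time $\le\tau$.
\end{Def}

\begin{Lemma}\label{lem:cover}
Fix $p$ and $s=(\delta,c)$, and write $R_\tau$ for $R^p_\tau(s)$.
\begin{enumerate}
\item
If $M\in p$ is a node of time $\delta$ with $c\subseteq M$, then $M^+$ is a
cover at $\delta$.
\item
If $S$ is a cover at $\tau$, and $\tau'>\tau$ is the time of a node, then
there is a cover $S'\supseteq S$ at $\tau'$ such that
$N'\cap V_{\xi_\zeta+1}\subseteq S'$ whenever $N'\in p$ is a node of time
$\tau'$ and $\zeta\in N'\cap R_\tau$.
\item
If $S$ is a cover at $\tau$, $N\in p$ is a node of time greater than
$\tau$, and $\zeta\in N\cap R_\tau$, then $N$ includes
$S\cap V_{\xi_\zeta+\omega}$ and $S\cap Z_\zeta$. In particular,
$R_\tau\cap W_\zeta\subseteq N$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) All subsets $A$ of $c$ lie in $M^+$. So if $\xi_A\in N$, then
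$V_{\xi_A+\omega}$ is a small element of $M^+\cap N$, and $M^+\lhd N$
applies.

(2) We may assume that no node has time strictly between $\tau$ and
$\tau'$. Put $R=R_\tau$. It is included in the union of the finitely many
nodes of time $\le\tau$, so $R\cap L\in L$ for each node $L$ of time
$\tau'$. Choose such an $L$ with $\xi:=\xi_{R\cap L}$ as large as possible.
Then $\xi\in S\cap L$, so $S\cap V_{\xi+\omega}\subseteq L$. Let
$S'=S[L^+,\xi]$. It contains $\tau'$ and $L\cap\xi$.

Let $N'$ be a node of time $\tau'$ and $\zeta\in N'\cap R$. Then
$\xi_\zeta\le\xi$ and $\xi_\zeta\in S$, so $\xi_\zeta\in L$. By
\eqref{eq:chain},
$N'\cap V_{\xi_\zeta+1}\subseteq L\cap V_{\xi+1}\subseteq S'$. Also
$N'\cap W_\zeta\subseteq\pi_\zeta''(L\cap\xi)$, where $\pi_\zeta$ is the
$<^*$--least map from $\xi_\zeta$ onto $W_\zeta$. By \eqref{eq:closed},
each site in $R_{\tau'}\setminus R$ lies in one of these sets
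$N'\cap W_\zeta$, so it has rank less than $\xi$. Moreover, $R_{\tau'}$ is
a subset of the tiny set
$R\cup\bigcup_{\zeta\in R}\pi_\zeta''(L\cap\xi)\in S'$, so
$R_{\tau'}\in S'$.

Now let $A\subseteq R_{\tau'}$ and $N$ be as in the definition of a cover
at $\tau'$, and put $\mu=\xi_A\in S'$. If $\mu\le\xi$, then
$\mu\in L^+\cap N$, and
$S'\cap V_{\mu+\omega}\subseteq L^+\cap V_{\mu+\omega}\subseteq N$. If
$\mu>\xi$, then $\mu=\xi_{A\cap R}\in S$, so
$S\cap V_{\mu+\omega}\subseteq N$. Thus $\xi\in N$, whence
$L^+\cap V_{\xi+1}\subseteq N$, and Lemma \ref{lem:hull} gives
$S'\cap V_{\mu+\omega}\subseteq N$.

(3) Take $A=\{\zeta\}$, and note that the $<^*$--least injection of
$Z_\zeta$ into $V_{\xi_\zeta+1}$ lies in $S\cap N$.
\end{proof}

The last lemma of this section is our tool for amalgamating skeletons.

\begin{Lemma}\label{lem:amalg}
Let $t,q\in\SSS$, let $U$ be a memory with $q\in U$, and let $K$ be active
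in $q$. Let $s$ be a station of $t$, and let $\tau$ be the time of a node
of $t$, not less than the time of $s$. Assume:
\begin{enumerate}
\item
$t\res U\in K$ and $q\res K\subseteq t$.
\item
The nodes of $q\res K$ have time less than $\tau$, and the sites in its
stations lie in $R^t_\tau(s)$.
\item
$q+v^t_\tau(s)$ has no violation of date less than $\tau$.
\end{enumerate}
Then $t\cup q$ is a skeleton.
\end{Lemma}
\begin{proof}
By (1), all times in $t$ are less than $\delta_K$, and $M^+\cap U\in K$ for
each node $M$ of $t$. So every site of $t$ which lies in $U$ lies in $K$.
By (2), $q$ has no node with time in $[\tau,\delta_K)$. We also have:
\begin{itemize}
\item[(i)]
A fact of $q$ which is located in $K$ and has time less than $\delta_K$ is
a fact of $t$.
\item[(ii)]
An arrow of $t$ which is located in $U$ has both ends in $K$, so $q$ has
the same arrow at time $\delta_K$.
\end{itemize}

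Let $L\in q$ and $M\in t$ be nodes, so that
$L^+\cap M^+\subseteq K\subseteq U$. If $\delta_L<\delta_K$, then
$L\res K\in t$ coheres with $M$. Otherwise $M^+\cap U\lhd L$, since $K$
coheres with $L$; so $M\res U$ coheres with $L$. Either way, $L$ coheres
with $M$ by Lemma \ref{lem:nodes}. A failure of (S4) would occur at a site
in $K$ and a time less than $\delta_K$, so it would be a failure in
$t\cup q\res K=t$.

Suppose that $t\cup q$ has a violation of date $\gamma$, with station
$s_1$, busy site $\zeta$, and marked site $\eta$.

\emph{Case 1: $\gamma\ge\delta_K$.} The facts about $\zeta$ and $\eta$ at
time $\gamma$ come from $q$, so $\zeta,\eta\in U$. If $s_1\in q$, the paths
lie in $U$, and (ii) gives a violation in $q$. If $s_1\in t$, then on each
path the first site in $U$ is a site of $t$, so it is in $K$. By (ii), we
get a violation in $q$ with station $(\delta_K,K\cap\Sigma)$.

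\emph{Case 2: $\gamma<\delta_K$ and $s_1\in t$.} Following the paths and
using (i), we see that the violation lies in $t$.

\emph{Case 3: $\gamma<\delta_K$ and $s_1\in q$.} The paths lie in $U$, and
all facts located in $U\setminus K$ come from $q$. If a path meets $K$, its
first site in $K$ lies in a station of $q\res K$, hence in $R^t_\tau(s)$.
From there on it stays in $K$ and uses arrows of $t$. So if $\gamma<\tau$,
we contradict (3).

Assume $\gamma\ge\tau$. Then the mark on $\eta$ comes from $t$, so
$\eta\in K$. If $\zeta\in K$ too, then $\zeta,\eta\in R^t_\gamma(s)$, and
we have a violation in $t$. If $\zeta\notin K$, the block making $\zeta$
busy belongs to $q$, and it cannot end before $\delta_K$. Since $q$ marks
$\eta$ at time $\delta_K$, (ii) gives a violation in $q$ of date
$\delta_K$.
\end{proof}

\section{The Forcing Poset}\label{sec:poset}

A condition in our poset $\PPP$ will be a skeleton together with finitely
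many \emph{entries} and \emph{labels}. We regard objects of different kinds
as tagged, so that they can be told apart. Write $\PPP_W=\PPP\cap W$ for a
memory $W$.

An \emph{entry} is a triple $(\alpha,n,\beta)$ with $\alpha<\lambda$ and
$n<\omega$, where $\beta\le\alpha$ if $\alpha<\rho$, and $\beta<2$
otherwise. The entries will collapse the ordinals below $\rho$ and add
$\lambda$ Cohen reals.

Each label is attached to a site, and its \emph{rank} is the rank of that
site. Labels and conditions are defined together, by recursion on rank. The
sites in $W_\zeta$ have smaller rank than $\zeta$, so $\PPP_{W_\zeta}$ is
known when we come to the labels at $\zeta$. If $G$ is generic for
$\PPP_{W_\zeta}$ and $J\subseteq\xi_\zeta\times W_\zeta$, put
\[
J[G]=\{x:\exists w\in G\;(x,w)\in J\},\qquad
\I_\zeta=\{J[G]:J\in\J_\zeta\}.
\]
Suppose that $W_\zeta$ is regular. Then $\zeta$ is an \emph{ideal site} iff
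$\I_\zeta$ is forced to be a non-trivial P-ideal on $\xi_\zeta$. It is a
\emph{filter site} iff $\I_\zeta$ is forced to be a family of subsets of
$\omega$ all of whose finite intersections are infinite. Other sites carry
no labels.

The labels at an ideal site $\zeta$ are the \emph{ideal labels} $(e,x,J)$,
where $e$ is a block at $\zeta$, $x<\xi_\zeta$, and $J\in\J_\zeta$. For two
of these, $\ell=(e,x,J)$ and $\ell'=(e',x',J')$, let $D(\ell,\ell')$ be the
statement ``$x\in J'[G]$''.

The labels at a filter site $\zeta$ are the \emph{points} $(\zeta,n)$ and
the \emph{restraints} $(\zeta,m,J)$, where $m,n<\omega$ and $J\in\J_\zeta$.
For a point $\ell=(\zeta,n)$ and a restraint $\ell'=(\zeta,m,J)$, let
$D(\ell,\ell')$ be the statement ``$n<m$ or $n\in J[G]$''.

A set $p$ \emph{meets} a statement about the $\PPP_{W_\zeta}$--extension
iff the statement is forced by some $w\in\PPP_{W_\zeta}$ with
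$w\subseteq p$.

\begin{Def}
A \emph{condition} is a finite set $p$, consisting of a skeleton $\sk(p)$,
entries, and labels, such that:
\begin{itemize}
\item[(C1)]
For each $(\alpha,n)$, $p$ has at most one entry $(\alpha,n,\beta)$.
\item[(C2)]
If $(e,x,J)\in p$ is an ideal label at $\zeta$, then $e\in\sk(p)$ and $e$
carries no other label of $p$. With $N,N'$ as in (S3) for $e$, we have
$x,J\in N'$, and $p$ meets the following statement:
\begin{quote}
$x\notin Y[G]$ for every $Y\in N\cap\Pow(\xi_\zeta\times W_\zeta)$ such
that $Y[G]$ is orthogonal to $\I_\zeta$, and $J_0[G]\subseteq^*J[G]$ for
every $J_0\in N\cap\J_\zeta$.
\end{quote}
\item[(C3)]
If $\ell,\ell'\in p$ are ideal labels at one site and the block of $\ell$
is the earlier one, or if they are a point and a restraint at one site,
then $p$ meets $D(\ell,\ell')$.
\end{itemize}
$\PPP$ is the set of conditions, ordered by $\supseteq$.
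\end{Def}

By \eqref{eq:chain}, (C2) does not depend on the choice of $N$ and $N'$. So
enlarging the skeleton of a condition gives a condition. Note that
$\PPP\subseteq\HHH$, and that a label belongs to a memory iff its site
does.

Call a label \emph{$\delta$--early} iff it is a point, or an ideal label
whose block starts at a time $\le\delta$. If $M$ is a node of $p$, and a
station of $p$ marks $\zeta\in M$ at time $\delta_M$, then
\begin{equation}\label{eq:early}
\text{every $\delta_M$--early label of $p$ at $\zeta$ belongs to $M$.}
\end{equation}
Indeed, the block of such a label ends before $\delta_M$ by (S4), and then
coherence puts the block, $x$ and $J$ into $M$.

For a memory $W$, let $p\res W$ consist of $\sk(p)\res W$, the entries of
$p$ with $\alpha\in W$, and the labels of $p$ at sites in $W$. For $K$
active in $p$, define $p\res K$ in the same way, but keep only the
$\delta_K$--early labels. Again $p\res X\in X$, although $p\res K$ need not
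be a condition. Let $p^W$ be the result of deleting from $p$ the labels at
sites outside $W$.

\begin{Lemma}\label{lem:basic}
Let $p\in\PPP$ and let $W$ be a memory.
\begin{enumerate}
\item
$p\res W$ and $p^W$ are conditions. If $X$ is a memory or is active in $p$,
then $p\cup p\res X$ is a condition, and it lies in every generic filter
containing $p$.
\item
If $p\res W\subseteq w\in\PPP_W$ and $\sk(w)$ is compatible with $\sk(p)$,
then $p\cup w\in\PPP$.
\item
If $W$ is regular, then $\PPP_W\subseteq_c\PPP$, and $p$ has a reduction
which includes $p\res W$.
\item
$\PPP$ has the $\kappa$--c.c.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Use Lemma \ref{lem:restrict}, and note that the witnesses for (C2) and
(C3) at a site in $W$ are subsets of $W$. For the last assertion, any
$p'\le p$ has the extension $p'\cup p'\res X$.

(2) The labels of $p\cup w$ at a site in $W$ all belong to $w$, and those
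at a site outside $W$ all belong to $p$. The same goes for entries.

(3) If $p$ extends two members of $\PPP_W$, then so does $p\res W$. Let
$r\in\SSS\cap W$ be a reduction of $\sk(p)$. Then $r\cup p\res W$ is a
condition, with skeleton $(r\cup\sk(p))\res W$, and it is a reduction of
$p$ by (2).

(4) Let $A$ be a maximal antichain, let $j$ be a Magidor embedding with
$\PPP,A\in\ran(j)$, and let $W=\ran(j)\cap\HHH$. Then $A\cap W$ is maximal
in $\PPP_W$, so $A=A\cap W$ by (3).
\end{proof}

Let $W$ be regular and let $G_W$ be $\PPP_W$--generic. By the lemma,
$p\in\PPP/G_W$ iff $p\res W\in G_W$ and $\sk(p)$ is compatible with
$\sk(w)$ for all $w\in G_W$. In particular,
\begin{equation}\label{eq:quot}
p\in\PPP/G_W\quad\text{iff}\quad p^W\in\PPP/G_W .
\end{equation}
Also, if $p\in\PPP/G_W$ and $p\res W\subseteq w\in G_W$, then
$p\cup w\in\PPP/G_W$. We shall need to extend $p$ while controlling the
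ranks of the new labels.

\begin{Lemma}\label{lem:complete}
Let $p\in\PPP/G_W$, let $a\subseteq\bigcup G_W$ be finite, and suppose that
all labels in $a\setminus p$ have rank $\le\beta$. Then there is a
$p'\in\PPP/G_W$ with $p\cup a\subseteq p'\subseteq p\cup\bigcup G_W$ such
that all labels in $p'\setminus(p\cup a)$ have rank less than $\beta$.
\end{Lemma}
\begin{proof}
Take $w\in G_W$ including $a\cup p\res W$. Obtain $p'$ from $p\cup w$ by
deleting the labels of rank $\ge\beta$ which are not in $p\cup a$. At a
site of rank greater than $\beta$, only labels of $p$ remain, and
$p\subseteq p'$. At a site of rank $\le\beta$, the witnesses for (C2) and
(C3) have only labels of rank less than $\beta$, so they survive. Thus $p'$
is a condition.
\end{proof}

\section{A Preservation Theorem}\label{sec:pres}

This section is devoted to the following result, which will show that
$\rho$ is not collapsed.

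\begin{Theorem}\label{thm:generic}
Let $U$ be a regular memory. Suppose that $p\in\PPP$ has a node $M$ with
$U,\PPP_U\in M$, and has the station $(\delta_M,M\cap U\cap\Sigma)$. Then
for each maximal antichain $A\in M$ of $\PPP_U$, $p$ forces that the
generic filter meets $A\cap M$.
\end{Theorem}

The proof is by induction on $|U|$. So fix $U$, and assume the theorem for
all regular memories of smaller size, in particular for those in $U$.

A counter-example $t\le p$ reflects to a stationary family of conditions,
and we get a contradiction by making $t$ compatible with one of them. The
obstacle is (C3), for the labels of $t$ which come after $\delta_M$. We
treat these one at a time. Treating a label at $\zeta$ requires extending
$t$ and the members of the family inside $W_\zeta$. This creates new
labels, but only of smaller rank, and (S5) keeps the extensions from
interfering with the rest of $t$.

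A \emph{family} is a set $\Phi$ of pairs $(q,K)$ such that $q\in\PPP_U$ and
$K$ is active in $q$. It is \emph{stationary} iff for each
$f:U^{<\omega}\to U$ there is a $(q,K)\in\Phi$ with $K$ closed under $f$.
We also use this notion in generic extensions. As usual, a countable union
of non-stationary families is non-stationary, and a function which assigns
an element of $K$ to each pair $(q,K)$ of a stationary family is constant
on a stationary subfamily. The \emph{root} of $(q,K)$ is the pair
$(q\res K,F)$, where $F$ is the finite set of sites in $K$ at which $q$ has
a label. The root belongs to $K$.

\begin{Def}
A \emph{position} is a tuple $(t,s,\tau,\Phi)$, where $t\in\PPP$, $s$ is a
station of $t$, $\tau$ is the time of a node of $t$ and is not less than
the time of $s$, and $\Phi$ is a family whose members have a common root
$(u,F)$, such that:
\begin{itemize}
\item[(P1)]
$u\subseteq t$, the nodes of $u$ have time less than $\tau$, and
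$R^t_\tau(s)$ contains the sites in $F$ and in the stations of $u$.
\item[(P2)]
Some cover for $\sk(t),s$ at $\tau$ contains $\Phi$, $U$ and $\PPP_U$.
\item[(P3)]
If $(q,K)\in\Phi$, $\ell\in t$ is a $\tau$--early label at a site in $F$,
and $\ell'\in q\setminus u$ is a label at the same site, then $q$ meets
$D(\ell,\ell')$.
\item[(P4)]
For stationarily many $(q,K)\in\Phi$, $\sk(q)$ is compatible with $\sk(t)$.
\end{itemize}
The \emph{weight} of the position is the natural sum of the ordinal powers
$\omega^{\operatorname{rank}(\ell)}$, over the ideal labels $\ell\in t$
whose blocks start after $\tau$.
\end{Def}

In (P3), $\ell'$ is a restraint, or an ideal label whose block starts after
$\delta_K$. So $D(\ell,\ell')$ is defined, and if $\ell\in u$ then $q$
meets it by (C3).

\begin{Lemma}\label{lem:key}
If $(t,s,\tau,\Phi)$ is a position, then $q$ is compatible with $t$ for
stationarily many $(q,K)\in\Phi$.
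\end{Lemma}
\begin{proof}
We use induction on the weight.

Suppose first that all the ideal labels of $t$ at sites in $F$ are
$\tau$--early. Take any $(q,K)$ as in (P4) with $t\res U\in K$; we check
that $t\cup q$ is a condition. If $t$ and $q$ both have an entry for
$(\alpha,n)$, then $\alpha\in K$, so the entry of $q$ is in $u\subseteq t$.
If $\ell\in t\setminus q$ and $\ell'\in q\setminus t$ are labels at one
site, then that site is in $K$, hence in $F$, and $\ell'\notin u$. Either
both are restraints, or $\ell$ is a point and $\ell'$ is a restraint, or
they are ideal labels and the block of $\ell$ is strictly earlier. In the
last two cases (P3) applies.

Otherwise, choose a label $\ell^*=(e,x,J^*)\in t$, with
$e=(\zeta,\sigma,\tau',c)$, such that $\zeta\in F$ and $\sigma>\tau$ is as
small as possible. Put $W=W_\zeta$ and $\xi=\xi_\zeta$, so $W$ is a regular
memory in $U$. Let $N,N'$ be as in (S3) for $e$. Let $\tau^-\ge\tau$ be the
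last time of a node of $t$ before $\sigma$, and put
\[
R=R^t_{\tau^-}(s),\qquad v=v^t_{\tau^-}(s).
\]
By Lemma \ref{lem:cover}, there is a cover $S$ at $\tau^-$ containing
$\Phi,U,\PPP_U$. We have $\zeta\in R\subseteq S$. Also $v\in S$, because
$v$ is a subset of a tiny set defined from $R$ and $\tau^-$. Two
observations will be needed.
\begin{itemize}
\item[(a)]
$S\cap V_{\xi+\omega}$ and $S\cap Z_\zeta$ are included in $N\cap N'$, and
$R\cap W\subseteq c$.
\item[(b)]
Consider the facts of $t$ which are located in $R\setminus W$ and have time
in $(\tau^-,\tau']$. The marks and arrows among them come only from $e$. If
one of these facts makes a site $\zeta_1$ busy, then
$W\subseteq W_{\zeta_1}$.
\end{itemize}
Here (a) is Lemma \ref{lem:cover}(3). For (b), such a mark has its time in
$[\sigma,\tau']$, when $\zeta$ is busy. So it is located at $\zeta$ by
(S5), and comes from $e$ by (S4). The source of an arrow is marked at the
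same time by the same station or block. Finally, any other block at a site
$\zeta_1\in R\setminus W$ which meets $(\tau^-,\tau']$ has no endpoint
there, so it makes $\zeta_1$ busy at $\sigma$. Then
$\zeta\in W_{\zeta_1}\cup\{\zeta_1\}$ by (S5).

\medskip
\emph{Step 1: choosing a generic filter on $\PPP_W$.}
In any $\PPP_W$--extension $\V[G_W]$, let $\Psi$ be the set of
$(q,K)\in\Phi$ such that $q\in\PPP/G_W$ and, for all $w\in G_W$, there is
no violation in $(q\cup w)+v$. This definition can be expressed in terms of
$\Phi,\PPP_U,\zeta,v$, all of which are in $S$. We claim that $G_W$ can be
chosen so that $t\in\PPP/G_W$ and $\Psi$ is stationary in $\V[G_W]$.

Let $\mathring f$ be a $\PPP_W$--name for a function from $U^{<\omega}$ to
$U$ which witnesses that $\Psi$ is non-stationary, if it is. For
$y\in U^{<\omega}$, let $A_y$ be a maximal antichain of $\PPP_W$ deciding
$\mathring f(y)$; then $A_y\in U$. Put
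$\Phi^W=\{(q^W,K):(q,K)\in\Phi\}$. The tuple $(t^W,s,\tau,\Phi^W)$ is a
position, with root $(u^W,F\cap W)$. Its weight is smaller, since $\ell^*$
has been deleted. So there is a $(q,K)\in\Phi$ such that $q^W$ is
compatible with $t^W$, $W,\PPP_W\in K$, and for each $y\in K^{<\omega}$,
$K$ contains $A_y$ and the values of $\mathring f(y)$ decided by members of
$A_y\cap K$.

Let $G$ be $\PPP$--generic with $q^W,t^W\in G$, and let $G_W=G\cap W$. By
\eqref{eq:quot}, $q,t\in\PPP/G_W$. For $w\in G_W$, the skeletons of $q,t,w$
have a common extension, so $(q,K)\in\Psi$. The condition
$q^W\cup q\res W\in G$ has the node $K$ and the station
$(\delta_K,K\cap W\cap\Sigma)$. By Theorem \ref{thm:generic} for $W$, $K$
is closed under the function named by $\mathring f$. So $\Psi$ is
stationary. Fix this $G_W$, and work in $\V[G_W]$.

\medskip
\emph{Step 2: the point $x$ is acceptable.}
For $(q,K)\in\Psi$, let $I_q\subseteq\xi$ be the intersection of the sets
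$J'[G_W]$, over all labels $(e',x',J')\in q\setminus u$ at $\zeta$; if
there are none, $I_q=\xi$. Their blocks start after $\delta_K$, and
$q\res W\in G_W$. So by (C2) and \eqref{eq:chain},
\begin{equation}\label{eq:almost}
J[G_W]\subseteq^* I_q\quad\text{for all }J\in K\cap\J_\zeta .
\end{equation}
Let $Y$ be the set of $y<\xi$ for which $\{(q,K)\in\Psi:y\in I_q\}$ is not
stationary. Given $J\in\J_\zeta\subseteq U$, the set $J[G_W]\cap Y$ is
countable, so some $(q,K)\in\Psi$ has $J\in K$ and
$I_q\cap J[G_W]\cap Y=\emptyset$. By \eqref{eq:almost}, $J[G_W]\cap Y$ is
finite. Thus $Y$ is orthogonal to $\I_\zeta$.

The set of $(y,w)\in\xi\times\PPP_W$ such that $w$ forces $y\in Y$ is
definable in $\HHH$ from parameters in $S$. By (a), it belongs to $N$.
Since $t\res W\in G_W$, clause (C2) for $\ell^*$ gives $x\notin Y$. That
is, $x\in I_q$ for stationarily many $(q,K)\in\Psi$.

\medskip
\emph{Step 3: closing off.}
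Let $T=S[N',\xi]$. By (a) and Lemma \ref{lem:hull}, using the maps
definable from $\zeta$ as in Lemma \ref{lem:cover}, we have
\[
T\cap Z_\zeta\subseteq N'\qquad\text{and}\qquad
N'\cap(W\cup\xi)\subseteq T .
\]
In particular $x\in T$. Now $W,\PPP_W\in N'$, the station $(\tau',c)$ is in
$t$, and $t\in\PPP/G_W$. So by Theorem \ref{thm:generic} for $W$, $G_W$
meets $A\cap T$ for every maximal antichain $A\in T$ of $\PPP_W$. Hence
$T[G_W]\cap\V=T$. Also $T[G_W]$ is elementary in the $H(\lambda)$ of
$\V[G_W]$, and it contains $\Psi$.

Call a family $\Psi'\in T[G_W]$ a \emph{refinement} iff it is stationary in
$\V[G_W]$, its members have a common root, and for each $(q',K)\in\Psi'$ we
have $q'\in\PPP/G_W$ and there is a $(q,K)\in\Psi$ such that:
\begin{itemize}
\item[$(*)$]
$q\subseteq q'\subseteq q\cup W$, and $q'$ meets $D(\ell^*,\ell')$ for
every label $\ell'\in q\setminus u$ at $\zeta$.
\end{itemize}
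Note that $(*)$ depends on $\ell^*$ only through $\zeta$ and $x$. The root
$(u',F')$ of a refinement belongs to $T$, and $u\subseteq u'$. Both
$u'\setminus u$ and $F'\setminus F$ are subsets of $W$. So, using Lemma
\ref{lem:basic}(1),
\begin{equation}\label{eq:root}
u'\setminus u\subseteq N'\cap\textstyle\bigcup G_W
\qquad\text{and}\qquad F'\subseteq F\cup c .
\end{equation}

For $t'\supseteq t$ in $\PPP/G_W$, let $a(t')$ be the set of $\tau'$--early
labels of $t'$ at sites in $c$. It is a finite subset of $\bigcup G_W$, and
it belongs to $T$ by \eqref{eq:early}. We shall find $t'\in\PPP/G_W$, with
$t\subseteq t'\subseteq t\cup W$, and a refinement $\Psi'$ with root
$(u',F')$, such that
\begin{equation}\label{eq:fix}
a(t')\subseteq u'\subseteq t' .
\end{equation}

We build conditions $t_n$ and refinements $\Psi_n$, with roots $(u_n,F_n)$,
such that $a(t_n)\subseteq u_n$. Let $t_0=t$. For each $(q,K)\in\Psi$ with
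$x\in I_q$ and $a(t)\in K$, add to $q$ some $w\in G_W$ which includes
$q\res W\cup a(t)$ and forces the statements in $(*)$. Then press down on
the roots. By Step 2 and elementarity, this can be done in $T[G_W]$, and it
yields $\Psi_0$.

Given $t_n$ and $\Psi_n$, let $\beta_n$ be the largest rank of a label in
$u_n\setminus t_n$, or $0$ if there is none. Then $\beta_n\in T$. Obtain
$t_{n+1}\supseteq t_n\cup u_n$ by applying Lemma \ref{lem:complete} to
$t_n$, $u_n\setminus u$ and $\beta_n$. If $\beta_n=0$, no labels are added,
so $t'=t_{n+1}$ and $\Psi'=\Psi_n$ satisfy \eqref{eq:fix}.

If $\beta_n>0$, then all labels in $a(t_{n+1})\setminus u_n$ have rank less
than $\beta_n$. For each $(q',K)\in\Psi_n$ with $a(t_{n+1})\in K$, apply
Lemma \ref{lem:complete} to $q'$, $a(t_{n+1})$ and $\beta_n$. This adds to
$q'$ only labels of rank less than $\beta_n$. Pressing down, again inside
$T[G_W]$, we get $\Psi_{n+1}$. The labels in $u_{n+1}\setminus u_n$ have
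rank less than $\beta_n$, so $\beta_{n+1}<\beta_n$. Hence the process
stops.

\medskip
\emph{Step 4: the next position.}
In $\V$, let $\Phi'$ be the family of all $(q',K)$ with root $(u',F')$ such
that $(*)$ holds for some $(q,K)\in\Phi$. Then $\Phi'\in T$ and
$\Psi'\subseteq\Phi'$. We show that $(t',s,\tau',\Phi')$ is a position.

By (a), (b) and \eqref{eq:closed}, $R\cup c$ is closed under the arrows of
$t'$ of time $\le\tau'$. Since $e$ has arrows to all of $c$,
\[
R^{t'}_{\tau'}(s)=R^t_{\tau'}(s)=R\cup c .
\]
Now (P1) follows from \eqref{eq:root} and \eqref{eq:fix}. By Lemma
\ref{lem:cover}(2), some cover for $\sk(t),s$ at $\tau'$ includes $T$. It
is a cover for $\sk(t'),s$ as well, since the reach is the same and $t'$
has all the nodes of $t$. This gives (P2).

For (P3), let $\ell\in t'$ be a $\tau'$--early label at $\eta\in F'$. If
$\eta\in W$, then $\eta\in c$, so $\ell\in a(t')\subseteq u'$, and (C3)
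applies. If $\eta\notin W$, then $\eta\in F$, and we have added no labels
at $\eta$ to $t$ or to the members of $\Phi$. By (b) and the minimality of
$\sigma$, either $\ell$ is $\tau$--early or $\ell=\ell^*$. So the old (P3)
or $(*)$ applies.

For (P4), it is enough to show that $\sk(q')$ and $\sk(t')$ are compatible
whenever $(q',K)\in\Psi'$ and $t'\res U\in K$. Let $(q,K)\in\Psi$ witness
$(*)$. There is no violation in $q+v$, so $\sk(q)\cup\sk(t)$ is a skeleton,
by Lemma \ref{lem:amalg} at $\tau^-$. We want to apply the same lemma to
$t'$ and $q'$ at $\tau'$. So put $v'=v^{t'}_{\tau'}(s)$, and suppose that
$q'+v'$ has a violation of date $\gamma<\tau'$, with station $s_1$, busy
site $\zeta_1$, and marked site $\eta$.

Take $w\in G_W$ including $q'\res W$ and $t'\res W$. Then
$q'\subseteq q\cup w$, and the members of $v'$ located in $W$ are facts of
$w$. There is no violation in $(q\cup w)+v$. So our violation uses a fact
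of $t$ which is located in $R\setminus W$ and has time in $(\tau^-,\tau')$.
By (b), there are two possibilities:
\begin{itemize}
\item[(I)]
$\zeta_1\notin W$ and $W\subseteq W_{\zeta_1}$.
\item[(II)]
$\eta=\zeta$ and $\gamma=\sigma$.
\end{itemize}
In either case one of the paths ends outside $W$, so $s_1\in q$. If both
end outside $W$, then they avoid $W$, and the violation lies in
$\sk(q)\cup\sk(t)$, which is impossible. This rules out (I), since there
$\eta\notin W_{\zeta_1}$ implies $\eta\notin W$. So (II) holds, and
$\zeta_1\in W$.

Let $\zeta_2$ be the first site in $W$ on the path to $\zeta_1$. The arrows
leading from $s_1$ to $\zeta$ and to $\zeta_2$ are located outside $W$, so
they come from $q$ or from $v$. They and $s_1$ have time $\le\tau^-$, as
$q$ has no node with time in $[\tau,\delta_K)$. So $\zeta$ and $\zeta_2$
are in the reach of $s_1$ at $\tau^-$ in the skeleton $\sk(q)\cup\sk(t)$.
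Lemma \ref{lem:cover}, applied to that skeleton, gives $\zeta_2\in N$. The
rest of the path uses arrows of $w$ of time $\le\sigma$, and $w$ has the
node $N\res W$. So $\zeta_1\in N\cap W$ by \eqref{eq:closed}. But now a
block of $w$ makes $\zeta_1$ busy at $\sigma$, while the station
$(\sigma,N\cap W\cap\Sigma)\in w$ marks it. This contradicts (S4), and
proves (P4).

The new position belongs to $\V$. It has smaller weight, since $\ell^*$ is
no longer counted and all labels in $t'\setminus t$ have rank less than
$\xi$. By induction, $q'$ is compatible with $t'$ for stationarily many
$(q',K)\in\Phi'$. For each of these, the corresponding $(q,K)\in\Phi$ has
$q$ compatible with $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Suppose that $t\le p$ is incompatible with every member of $A\cap M$. We
may assume that $t$ extends some $a\in A$. Let $q_0\in\PPP_U$ be a
reduction of $t$ which includes $t\res U$. Then $q_0$ is also incompatible
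with every member of $A\cap M$, and $K_0=M\cap U$ is active in $q_0$. By
Lemma \ref{lem:basic}, we may replace $q_0$ by $q_0\cup q_0\res K_0$, and
then $t$ by $t\cup q_0$. Thus $t\res U=q_0$, and the root $(u,F)$ of
$(q_0,K_0)$ satisfies $u\subseteq t$.

Let $\Phi$ be the family of all $(q,K)$ with root $(u,F)$ such that $q$ is
incompatible with every member of $A\cap K$. Then $\Phi\in M$. It is
stationary, because $(q_0,K_0)\in\Phi$ and $K_0$ is closed under every
$f:U^{<\omega}\to U$ in $M$.

Put $\tau=\delta_M$ and $s=(\tau,K_0\cap\Sigma)$. We check that
$(t,s,\tau,\Phi)$ is a position. The reach is $K_0\cap\Sigma$, so (P1)
holds, and $M^+$ witnesses (P2). The $\tau$--early labels of $t$ at sites
in $F$ belong to $u$, which gives (P3). If $(q,K)\in\Phi$, then the members
of $v^t_\tau(s)$ of time less than $\tau$ are facts of $u=q\res K$, and
hence of $q$. So Lemma \ref{lem:amalg} applies whenever $t\res U\in K$, and
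(P4) holds.

By Lemma \ref{lem:key}, there is a $(q,K)\in\Phi$ such that $a\in K$ and
$q$ is compatible with $t$. Then $q$ is compatible with $a\in A\cap K$,
contrary to the definition of $\Phi$.
\end{proof}

\section{Consistency of $\PID$ with Large Continuum}\label{sec:final}

It remains to see that the labels do their job. If $p\in\PPP$ and $M$ is a
node with $p\in M$, then $M$ can be added to $p$. We can also add the
station $(\delta_M,M\cap X\cap\Sigma)$, where $X$ is $\HHH$ or a memory,
since all blocks of $p$ end before $\delta_M$. Let $G$ be $\PPP$--generic,
and write $G_W=G\cap W$ for regular $W$.

\begin{Lemma}\label{lem:omega1}
$\rho$ is the $\omega_1$ of $\V[G]$, and of each $\V[G_W]$.
\end{Lemma}
\begin{proof}
The entries make every $\alpha<\rho$ countable in $\V[G_W]$. Suppose that
$p\in\PPP$ and $\mathring f$ names a map from $\omega$ to $\rho$. Choose
maximal antichains $A_n$ deciding $\mathring f(n)$. They are small, so some
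regular memory $U$ includes them all. Take a node $M$ containing $p$, $U$,
$\PPP_U$, and the functions on the $A_n$ which give the decided values. Add
$M$ and $(\delta_M,M\cap U\cap\Sigma)$ to $p$. By Theorem
\ref{thm:generic}, the result forces
$\ran(\mathring f)\subseteq\delta_M$.
\end{proof}

\begin{Lemma}\label{lem:ideal}
If $\zeta$ is an ideal site, then in $\V[G]$ there is an uncountable
$H\subseteq\xi_\zeta$ such that each countable subset of $H$ is included in
a member of $\I_\zeta$.
\end{Lemma}
\begin{proof}
Put $W=W_\zeta$. Given $p\in\PPP$ and $\gamma<\rho$, we first extend $p$ to
have a label at $\zeta$ whose block starts after $\gamma$. Take a node $N$
containing $p,\zeta,\gamma$, and let $\sigma=\delta_N$. Obtain $p_1$ by
adding $N$ and the station $s_1=(\sigma,N\cap\Sigma)$ to $p$.

Consider a $\PPP_W$--generic $G'$ with $p_1\in\PPP/G'$. In $\V[G']$, $N$ is
countable and $\I_\zeta$ is a non-trivial P-ideal. So there are
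$x<\xi_\zeta$ and $J\in\J_\zeta$ satisfying the statement in (C2), with
$x_0\in J[G']$ for all labels $(e_0,x_0,J_0)\in p$ at $\zeta$. Let
$w\in G'$ force this and include $p_1\res W$. Then $p_1\cup w$ is a
condition, and so is $p_2=(p_1\cup w)\setminus\{s_1\}$. Note that
$s_1\notin w$, since $\zeta\notin W$, and that $w$ has the station
$(\sigma,N\cap W\cap\Sigma)$.

Take a node $N'$ containing $p_2,x,J$. Put $\tau=\delta_{N'}$,
$c=N'\cap W\cap\Sigma$, and $e=(\zeta,\sigma,\tau,c)$. Add $N'$,
$(\tau,c)$, $e$ and $(e,x,J)$ to $p_2$. Apart from the marks of $e$, all
marks of time $\ge\sigma$ are located in $W$. So (S4) holds, and $e$ does
not supply the busy site of a violation. Any other violation has date less
than $\tau$. It would give a violation in $p_1\cup w$, where $s_1$ marks
$\zeta$ at time $\sigma$. Thus we have a condition.

Now let $H$ be the set of $x$ occurring in labels $(e,x,J)\in\bigcup G$ at
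$\zeta$. Their blocks are disjoint and cofinal in $\rho$. Distinct labels
have distinct $x$: the earlier $x$ belongs to the node $N$ of the later
block by \eqref{eq:chain}, and singletons are orthogonal, so (C2) applies.
Hence $H$ is uncountable. Any countably many of these labels are followed
by another, $(e',x',J')$, and $J'[G_W]$ contains all their points by (C3).
\end{proof}

\begin{Lemma}\label{lem:filter}
If $\zeta$ is a filter site, then $\I_\zeta$ has an infinite
pseudo-intersection in $\V[G]$.
\end{Lemma}
\begin{proof}
Let $p\in\PPP$ and $W=W_\zeta$. For any $J\in\J_\zeta$ we can add the
restraint $(\zeta,m,J)$, if $m$ is above all points of $p$ at $\zeta$. We
can also add arbitrarily large points $(\zeta,n)$. To do so, take a
reduction of $p$ including $p\res W$, extend it to a $w\in\PPP_W$ which
forces some large $n$ into the finitely many sets named by the restraints
of $p$ at $\zeta$, and form $p\cup w\cup\{(\zeta,n)\}$. So
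$\{n:(\zeta,n)\in\bigcup G\}$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
$\PPP$ has the $\kappa$--c.c., and $\rho=\omega_1$ in $\V[G]$.

To prove $\PID$, let $\mathring\I$ name a non-trivial P-ideal on a cardinal
$\theta$. Enlarging the underlying set, we may assume $\theta\ge\lambda$.
Mixing with a name for the ideal of all countable subsets of $\theta$, we
may assume that every condition forces $\mathring\I$ to be a non-trivial
P-ideal. Let $j:H(\bar\chi)\to H(\chi)$ be a Magidor embedding, with $\chi$
large and $\PPP,\theta,\mathring\I\in\ran(j)$. Let $W=\ran(j)\cap\HHH$ and
$j(\xi)=\theta$. Then $W$ is regular, $|W|\le\xi<\kappa$, and $j$ maps
$j^{-1}(\PPP)$ isomorphically onto $\PPP_W$. By elementarity, this
isomorphism carries $j^{-1}(\mathring\I)$ to a $\PPP_W$--name for a
non-trivial P-ideal on $\xi$. Let $\J$ be the set of
$J\subseteq\xi\times\PPP_W$ whose value is forced to lie in that ideal.
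Then $\zeta=(W,\xi,\J)$ is an ideal site.

Since $\PPP_W\subseteq_c\PPP$, the filter $\bar G=j^{-1}[G]$ is generic,
and $j$ extends to an elementary map from $H(\bar\chi)[\bar G]$ to
$H(\chi)[G]$. It sends $\I_\zeta$ to the ideal $\I$ named by $\mathring\I$.
So $j''I\subseteq j(I)\in\I$ for all $I\in\I_\zeta$. If $H$ is as in Lemma
\ref{lem:ideal}, then $j''H$ is uncountable and
$[j''H]^{\le\omega}\subseteq\I$.

Next, consider a family in $\V[G]$ of fewer than $\kappa$ subsets of
$\omega$, all of whose finite intersections are infinite. We may choose
nice names for its members so that this is forced by every condition. By
the $\kappa$--c.c., these are $\PPP_W$--names for some regular $W$, so the
family is $\I_\zeta$ for a filter site $\zeta$. By Lemma \ref{lem:filter},
$\pp\ge\kappa$. Now Theorem \ref{thm:b} gives
$\aleph_1<\kappa\le\pp\le\bb\le\aleph_2$, so $\pp=\kappa=\aleph_2$.

Finally, for $\rho\le\alpha<\lambda$, let $r_\alpha\in2^\omega$ be given by
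the entries $(\alpha,n,\beta)\in\bigcup G$. If $W$ is regular and
$\alpha\notin W$, then $r_\alpha$ is a Cohen real over $\V[G_W]$, since
adding entries at $\alpha$ does not affect membership in $\PPP/G_W$. Every
real lies in some $\V[G_W]$, so each meager set contains fewer than
$\kappa$ of the $r_\alpha$. Hence $\mathrm{non}(\mathcal M)\le\kappa$ and
$\mathrm{cov}(\mathcal M)\ge\lambda$. Since
$\pp\le\mathrm{non}(\mathcal M)$, and since counting nice names gives
$\cc\le\lambda^{<\kappa}=\lambda$, the proof is complete.
\end{proof}

\end{document}
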